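\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools,enumitem,hyperref}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\ve}{\varepsilon}
\newcommand{\one}{\mathbf 1}

\begin{document}
\title[Non-radiative solutions of the critical wave equation]
{Classification of non-radiative solutions of one sign for the 3D energy-critical wave equation}
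\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the nonnegative solutions of
\[
\partial_t^2u-\Delta u=u^5,\quad (t,x)\in\R\times\R^3,
\]
which are bounded in the energy space and have no radiation in either sense of time.
Apart from $0$, they are the translates, dilates and Lorentz transforms of the ground state
$W(x)=(1+|x|^2/3)^{-1/2}$. There is no symmetry assumption and no restriction on the energy.

It follows that a collision of ground states of the same sign is never elastic, whatever their
number, velocities and scales. For the nonlinearity $|u|^5$, we obtain all the bounded
non-radiative solutions, with no sign assumption.

The proof combines the positivity of the two fundamental solutions, the convexity of the
nonlinearity and the resonance of the linearized operator.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Main results}
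This article deals with the focusing energy-critical wave equation in dimension $3$,
\begin{equation}\label{wave}
\Box u:=\partial_t^2u-\Delta u=u^5 .
\end{equation}
A \emph{solution} is such that $\vec u=(u,\partial_tu)$ is continuous in time with values in
$\cE=\dot H^1(\R^3)\times L^2(\R^3)$, and $u\in L^5_{t,\rm loc}L^{10}_x$. We use freely the Strichartz
estimates, the small data theory and the finite speed of propagation; see \cite{KM}.
A \emph{bounded global solution} is defined on $\R$ and satisfies $\sup_t\|\vec u(t)\|_\cE<\infty$.

For a function $Q$ on $\R^3$ and $\ell\in\R^3$, $|\ell|<1$, set
\[
Q_\ell(x)=Q\Bigl(x+\Bigl(\frac1{\sqrt{1-|\ell|^2}}-1\Bigr)\frac{(\ell\cdot x)\ell}{|\ell|^2}\Bigr),\qquad Q_0=Q.
\]
If $Q\in\dot H^1\setminus\{0\}$ solves $-\Delta Q=Q^5$, then for $\lambda>0$ and $y\in\R^3$,
\begin{equation}\label{tw}
P(t,x)=\lambda^{-\frac12}Q_\ell\Bigl(\frac{x-\ell t-y}{\lambda}\Bigr)
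\end{equation}
solves \eqref{wave}. It is a \emph{traveling wave} of scale $\lambda$, velocity $\ell$ and center
$c_P(t)=y+\ell t$. We reserve the word \emph{soliton} for the case where $Q$ is the ground state
\[
W(x)=\Bigl(1+\frac{|x|^2}3\Bigr)^{-\frac12},
\]
and we denote by $\cW$ the set of solitons. By \cite{CGS}, every nonnegative traveling wave is a soliton.

The following description of the dynamics is due to Duyckaerts, Jia, Kenig and Merle.

\begin{theorem}[{\cite[Theorem 2]{DKM19}, \cite[Theorem 1.1]{DJKM}}]\label{th:0}
Let $u$ be a bounded global solution of \eqref{wave}. There exist finite energy free waves $v_\pm$
such that, for all $A\in\R$,
\[
\lim_{t\to\pm\infty}\int_{|x|>|t|+A}|\nabla_{t,x}(u-v_\pm)|^2\,dx=0 .
\]
Moreover, there exist $t_n\to+\infty$, $J\ge0$ and traveling waves $P^k_n$, $1\le k\le J$, whose
profiles $Q^k$ and velocities $\ell^k$ do not depend on $n$, such that
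\[
\Bigl\|\vec u(t_n)-\vec v_+(t_n)-\sum_{k}\vec P_n^k(t_n)\Bigr\|_\cE\to0 .
\]
Their scales $\lambda^k_n$ and their centers $x_n^k$ at time $t_n$ satisfy $|x^k_n|\le t_n$ and, for $k\ne m$,
$\lambda^k_n/\lambda^m_n+\lambda^m_n/\lambda^k_n+|x^k_n-x^m_n|/\lambda^k_n\to\infty$.
\end{theorem}

The solution is called \emph{non-radiative} if $v_+=v_-=0$, that is,
\begin{equation}\label{NR}
\lim_{t\to\pm\infty}\int_{|x|>|t|+A}|\nabla_{t,x}u|^2\,dx=0\quad\text{for all }A\in\R .
\end{equation}
Traveling waves are non-radiative, and an elastic collision would be another example.
Duyckaerts, Kenig and Merle conjecture in \cite{DKM20} that traveling waves are the only nonzero
examples, even when \eqref{NR} is required for $A=0$ only. Our main result proves this rigidity,
under \eqref{NR}, for bounded solutions of one sign.

\begin{theorem}[Classification of non-radiative solutions]\label{th:1}
Let $u\ge0$ be a bounded global solution of \eqref{wave} satisfying \eqref{NR}. Then $u=0$ or $u\in\cW$.
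\end{theorem}

The sign condition can be read on the solitons along a single sequence of times. This gives the second result.

\begin{theorem}[Inelasticity of collisions]\label{th:2}
Let $J\ge1$ and let $\ell^1,\dots,\ell^J$ be any velocities, distinct or not. Let $u$ be a bounded global
solution of \eqref{wave}. Assume that there exist $t_n\to+\infty$ and solitons $P^k_n\in\cW$ of
velocities $\ell^k$ such that
\[
\Bigl\|\vec u(t_n)-\sum_{k=1}^J\vec P^k_n(t_n)\Bigr\|_\cE\to0 .
\]
Then either $u$ is a single soliton, or $v_-\neq0$.
\end{theorem}

Nothing is assumed on the scales, the centers or the rate of convergence. Thus Theorem~\ref{th:2}
covers concentrating or expanding solitons, towers of bubbles, and any number of clusters of solitons
sharing a velocity. For the nonlinearity $|u|^5$, the classification is complete.

\begin{corollary}\label{co}
The bounded global solutions of $\Box u=|u|^5$ on $\R\times\R^3$ which satisfy \eqref{NR} are $0$ and the solitons.
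\end{corollary}

\begin{remark}
Our starting point is the work of Martel and Merle in dimension $5$. They construct an inelastic
two-soliton in \cite{MM18}. In \cite{MM26}, they classify the multi-solitons with distinct collinear
velocities and fixed scales which converge at the rate $t^{-1/2-\delta}$, and use this to extend the
inelasticity statement. Their method computes the radiation from a refined approximate solution, and so
requires precise asymptotics. We use no approximate solution. Since the dimensions differ, our results
do not contain theirs. For the construction of multi-solitons of \eqref{wave}, see \cite{Ka}.
\end{remark}

\begin{remark}
For radial solutions of \eqref{wave}, the conjecture is proved in \cite{DKM13}, where it is the key to the
soliton resolution. See \cite{DKM23,JL} for inelasticity in other symmetric settings. Without symmetry, it is
proved in \cite{DKM20} near a soliton, and for global solutions of energy less than twice that of $W$.
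Recently, Chen, Holmer and Shen \cite{CHS} obtained the decomposition of Theorem \ref{th:0} along a
subsequence of any sequence of times, and proved that nonzero solutions with the compactness property are
traveling waves. In these nonradial rigidity statements, the hypotheses leave room for only one soliton.
We do not use \cite{CHS}.
\end{remark}

\begin{remark}
We do not prove the conjecture for sign-changing solutions of \eqref{wave}. Both the sign and the dimension
are essential to our argument, whose mechanism is as follows. A non-radiative solution equals both the
retarded and the advanced potential of $u^5$. Hence the rest of the solution acts on a given soliton
as a nonnegative incoming wave, and also as a nonnegative outgoing wave. Because of the resonance, the first
makes the scale increase and the second makes it decrease. Both must then vanish.

The use of the positivity of the fundamental solution goes back at least to John \cite{Jo}. The mechanism
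above is a hyperbolic counterpart of Schoen's argument for the Yamabe equation, in which the Pohozaev
identity forbids a positive regular part at a bubble; see \cite{LZ}.
\end{remark}

\subsection{Organisation of the article}
In Section \ref{S:2}, we write \eqref{NR} as a pair of integral equations, reduce Theorem \ref{th:2} and
Corollary \ref{co} to Theorem \ref{th:1}, and prove a bound which prevents the solitons from expanding.

In Section \ref{S:3}, we show that the absence of radiation passes to local limits.

Section \ref{S:4} contains a Liouville theorem for supersolutions of the linearized integral equations.

In Section \ref{S:5}, we follow one soliton in time, ignoring all the others. If it persists for a time $L$
in both directions, then the solution is locally at a distance $O(L^{-5/2})$ from $\cW$.
This is the main estimate of the article.

In Section \ref{S:6}, we prove Theorem \ref{th:1}. The main estimate is too small to allow a second soliton,
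whose field would be of size $L^{-1}$. Being summable, it also excludes concentration.

\section{Preliminaries}\label{S:2}
\subsection{Notation}
We write $r=|x|$, $\langle x\rangle=(1+r^2)^{1/2}$, $f^-=\max(-f,0)$ and
$\|f\|_{S(\Omega)}=\|\one_\Omega f\|_{L^5_tL^{10}_x}$. The letter $K$ denotes a compact subset of $\R^4$, and
$B(X,\rho)$ is a Euclidean ball of $\R^4$. The advanced and retarded potentials are
\[
\cG_\pm F(t,x)=\frac1{4\pi}\int F(t\pm|x-y|,y)\frac{dy}{|x-y|}.
\]
They preserve positivity, are adjoint to each other, commute with translations and Lorentz boosts, and act as
$(-\Delta)^{-1}$ on functions of $x$. In particular, $P=\cG_\pm P^5$ for $P\in\cW$.

Set $V=5W^4$, $\Lambda W=\frac12W+x\cdot\nabla W$, and
\[
\cZ_0=\operatorname{span}\{\Lambda W,\partial_jW\},\qquad
\cZ=\operatorname{span}\{\Lambda W,\partial_jW,t\partial_jW\}\qquad(j=1,2,3).
\]
The space $\cZ$ is the tangent space to $\cW$ at $W$. We use the nondegeneracy of $W$ in the following form:
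for a continuous function $z$,
\begin{equation}\label{nd}
\langle x\rangle^{-1}Vz\in L^1\ \text{ and }\ z=(-\Delta)^{-1}(Vz)\quad\Longleftrightarrow\quad z\in\cZ_0 .
\end{equation}
Indeed, by stereographic projection, $z/W$ becomes an $L^1$ solution of $-\Delta_{\mathbb S^3}\tilde z=3\tilde z$,
that is, a spherical harmonic of degree one.

Let $\Theta(t,x)=\langle x\rangle^{-1}(1+|t|+r)^{5/2}\ge1$. Since
\[
(V\Theta)(t\pm|x-y|,y)\lesssim(1+|t|+r)^{\frac52}\langle y\rangle^{-5}+\langle y\rangle^{-\frac52},
\]
Newton's formula for radial potentials gives
\begin{equation}\label{Th}
\cG_\pm(\one_{r>R}V\Theta)\lesssim(1+R)^{-\frac12}\Theta\quad\text{for all }R\ge0 .
\end{equation}
We fix $R_0\ge2$ such that the left-hand side is at most $\Theta/4$ for $R=R_0$, and we set
$C_k=\{|t-k|\le2,\ r\le R_0\}$ for $k\in\Z$. From the definition of $\cG_\pm$, for some $L_K>0$,
\begin{equation}\label{G1}
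\cG_\pm\one_K\lesssim_K\langle x\rangle^{-1}\one_{|t\pm r|\le L_K},\qquad
\cG_\pm\one_{C_k}\gtrsim\langle x\rangle^{-1}\one_{|t\pm r-k|\le1}.
\end{equation}
Finally, if $\Sigma\subset\R^3$ is a plane or a sphere, integration along the normals gives
\begin{equation}\label{tr}
\int_\Sigma f^4\le4\int|f|^3|\nabla f|\lesssim\|\nabla f\|_{L^2}^4 .
\end{equation}

\subsection{Integral formulation}
\begin{lemma}\label{le:int}
If $\vec u\in C(\R,\cE)$ satisfies \eqref{NR} and $\Box u=F$ with $0\le F\in L^1_{\rm loc}L^2$, then $u=\cG_+F=\cG_-F$.
Conversely, a nonnegative bounded global solution of \eqref{wave} such that
\begin{equation}\label{IE}
u=\cG_+u^5=\cG_-u^5
\end{equation}
is non-radiative.
\end{lemma}
\begin{proof}
Let $0\le\varphi\in C_c^\infty(\R^4)$ and $\psi(t)=-\int_t^\infty\cG_-\varphi(s)\,ds$. For large $t$, $\psi$ is a finite
energy free wave, supported in $\{r\ge t-A\}$ for some $A$. Green's formula gives, for large $T$,
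\begin{equation}\label{Gr}
\int u\varphi=\int_{t<T}F\,\cG_-\varphi-\bigl(\vec u(T),\vec\psi(T)\bigr)_\cE .
\end{equation}
Under \eqref{NR}, the last term tends to $0$, so $u=\cG_+F$ by monotone convergence.
For any bounded global solution, Theorem \ref{th:0} and \eqref{Gr} applied to $v_+$ give
\begin{equation}\label{v+}
\lim_{T\to+\infty}\bigl(\vec u(T),\vec\psi(T)\bigr)_\cE=-\int v_+\varphi .
\end{equation}
Hence $u=\cG_+u^5$ implies $v_+=0$. The other sign follows by time reversal.
\end{proof}

\begin{proof}[Proof of Corollary \ref{co} and Theorem \ref{th:2}, assuming Theorem \ref{th:1}]
In the corollary, Lemma~\ref{le:int} gives $u=\cG_+|u|^5\ge0$, so that $u$ solves \eqref{wave}.

Let $u$ be as in Theorem \ref{th:2}. By dispersion, $\vec\psi(t_n)$ tends weakly to $0$ after any sequence of
dilations and translations in space. So $(\vec P^k_n(t_n),\vec\psi(t_n))_\cE\to0$, and $v_+=0$ by \eqref{v+}.
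For $P\in\cW$, the free wave with data $\vec P(t_n)$ at time $t_n$ equals $\cG_+(\one_{t>t_n}P^5)\ge0$ for $t<t_n$.
By Duhamel's formula,
\[
u^-\le|e_n|+\cG_+\bigl(\one_{t<t_n}(u^-)^5\bigr)\quad\text{for }t<t_n,
\]
where $e_n$ is a free wave whose energy tends to $0$. By the Strichartz estimates, the continuous function
$N(T)=\|u^-\|_{S([T,t_n]\times\R^3)}$ satisfies $N\le o(1)+CN^5$ and $N(t_n)=0$. Hence $N=o(1)$ uniformly in $T$,
and $u\ge0$. If $v_-=0$, Theorem \ref{th:1} applies. Lastly, $u\ne0$ since
$\|\sum_kP_n^k(t_n)\|_{L^6}\ge\|W_{\ell^1}\|_{L^6}$.
\end{proof}

We denote by $\cN_M$ the set of nonnegative global solutions of \eqref{wave} satisfying \eqref{NR}, or equivalently
\eqref{IE}, and $\sup_t\|\vec u(t)\|_\cE\le M$. It is invariant under translations, scaling and time reversal.
A solution with finite $S(\R^4)$ norm scatters to $v_+$. By the small data theory, it follows that
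\begin{equation}\label{zero}
u\in\cN_M\ \text{ and }\ \|u\|_{S(\R^4)}<\infty\quad\Longrightarrow\quad u=0 .
\end{equation}
From now on, constants may depend on $M$.

\subsection{An estimate outside light cones}
\begin{lemma}\label{le:ch}
For any $u\in\cN_M$,
\[
\sup_{(t_0,x_0)}\int_{|x-x_0|>|t-t_0|}\frac{u^5}{|x-x_0|}\,dx\,dt<\infty .
\]
\end{lemma}
\begin{proof}
Let $U(t,R)$ be $R$ times the mean of $u(t)$ on $\{r=R\}$. By \eqref{IE},
\[
U=\frac1{8\pi}\int\frac{dy}{|y|}\int_{|R-|y||}^{R+|y|}u^5(t\pm s,y)\,ds,\qquad
(\partial_R\mp\partial_t)U=\frac1{4\pi}\int_{|y|>R}u^5\bigl(t\pm(|y|-R),y\bigr)\frac{dy}{|y|}.
\]
Thus $|\partial_tU|\le\partial_RU$ and, for almost every $t_0$,
\begin{equation}\label{U}
8\pi U(t_0,R)=\int_{0<r-|t-t_0|<R}\frac{u^5}r\,dx\,dt .
\end{equation}
It follows that $q=\lim_{R\to\infty}U(t,R)\in[0,\infty]$ exists and is independent of $t$. It is also independent
of the origin in space, because $q=\lim(2\pi R^2)^{-1}\int_{r<R}u(t)$. By Fatou's lemma, the supremum in the statement
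is at most $8\pi q$. We may assume that \eqref{U} holds for $t_0=0$, and we prove that $q<\infty$ by an iteration
of the type used in \cite{LSWW}.

A free wave $v$ is represented isometrically, up to a constant, by its radiation profile
$g\in L^2(\R\times\mathbb S^2)$. The sum of the limits as $t\to\pm\infty$ of its energy in $\Omega_R=\{r>|t|+R\}$ is
a constant multiple of $\|g\|^2_{L^2(|s|>R)}$; see \cite{Fr,LSW}. By \cite[Proposition 1.6]{LSW}, if $g$ is supported
in $\{|s|\le b\}$, then
\begin{equation}\label{lsw}
\|v\|_{S(\Omega_R)}\lesssim_\kappa(b/R)^\kappa\|g\|_{L^2}\quad\text{for }R\ge b,\ 0<\kappa<\tfrac15 .
\end{equation}
Now let $v$ have data $\vec u(0)$. Fix $\kappa\in(\frac16,\frac15)$, take $R_*$ large, and set $R_j'=2^jR_*$ and
$a_j=\|u\|_{S(\Omega_{R'_j})}$. By the small data theory, $a_j\le2\|v\|_{S(\Omega_{R'_j})}$, and $\sup_ja_j$ is as small as we wish.
By \eqref{NR} and the energy estimate for $u-v$ in $\Omega_{R'_j}$, we have $\|g\|_{L^2(|s|>R'_j)}\lesssim a_j^5$.
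Splitting $g$ dyadically and using \eqref{lsw}, we get
\[
a_j\lesssim2^{-\kappa j}+\sum_{0\le i\le j}2^{-\kappa(j-i)}a_i^5 ,
\]
with a constant independent of $R_*$. By induction, $a_j\lesssim2^{-j/6}$. By \eqref{U} and the Cauchy--Schwarz inequality in $x$,
$U(0,R'_{j+1})-U(0,R'_j)\lesssim(R'_j)^{1/2}a_j^5\lesssim_{R_*}2^{-j/3}$. Hence $q<\infty$.
\end{proof}

\section{Compactness of non-radiative solutions}\label{S:3}
\subsection{An estimate near light cones}
To pass to the limit in \eqref{IE}, we need the distant part of a light cone to contribute little, uniformly in the solution.

\begin{lemma}\label{le:cone}
Let $u\in\cN_M$ and $A\ge1$. For large $T$,
\[
\int_{T\le|t|\le2T}\int_{|r-|t||\le A}u^5\,dx\,dt\lesssim_AT^{1-\frac1{160}} .
\]
\end{lemma}
\begin{proof}
By symmetry, consider $t>0$. Let $\tau=\sqrt T$, $I=[t_0,t_0+\tau]$ with $t_0\in[T,2T]$, and
$\Gamma=\{t\in I,\ |r-t|\le A\}$. It suffices to show that $\int_\Gamma u^5\lesssim\tau^{79/80}$.

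\emph{Reduction to null slabs.}
Tile $\R^3$ by cubes $D$ of side $\tau$, and let
$a_D=\|\nabla_{t,x}u(t_0)\|_{L^2(5D)}+\|u(t_0)\|_{L^6(5D)}$. Then $\sum_Da_D^6\lesssim1$. Hence, except for $O(1)$ cubes,
the small data theory and the finite speed of propagation give $\|u\|_{L^8(I\times D)}\lesssim a_D$.
By \eqref{tr} and H\"older's inequality, these cubes contribute at most
\[
C\Bigl(\int_\Gamma u^4\Bigr)^{\frac34}\Bigl(\sum_Da_D^8\Bigr)^{\frac14}\lesssim\tau^{\frac34}.
\]
Since $\tau^2=T$, for each remaining cube the set $\Gamma\cap(I\times D)$ is covered by $O(1)$ slabs
$\{|x\cdot e-t-s|\le\frac12\}$ with $|e|=1$. After a rotation and a translation, we have to bound $\int_{I\times\Pi}v^5$, where
$\Pi=\{|z_1|\le\frac12\}$ and $v(t,z)=u(t,z+te_1)$. Note that
\begin{equation}\label{eqv}
\bigl(\partial_t^2-2\partial_t\partial_1-\partial_2^2-\partial_3^2\bigr)v=v^5 .
\end{equation}

\emph{Estimate in a null slab.}
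Let $\xi$ be bounded, smooth and nondecreasing, with $\xi'=1$ on $[-\frac12,\frac12]$.
The local conservation of energy and momentum gives
\[
\frac d{dt}\int\xi(x_1-t)\Bigl(\frac12|\nabla_{t,x}u|^2-\frac16u^6+\partial_tu\,\partial_1u\Bigr)
=-\int\xi'(x_1-t)(\partial_tu+\partial_1u)^2 .
\]
Hence $\|\partial_tv\|_{L^2(\R\times\Pi)}\lesssim1$. For $\sigma\ge1$, let $\bar v(t)=\sigma^{-1}\int_t^{t+\sigma}v$.
Then $\|v-\bar v\|_{L^2(\R\times\Pi)}\lesssim\sigma$, and by interpolation with the $L^6$ bound,
\[
\int_{I\times\Pi}|v-\bar v|^5\lesssim\sigma^{\frac12}\tau^{\frac34}.
\]
Let $0\le\chi\le1$ be a cut-off function adapted to a box of size $\sigma\times1\times\sqrt\sigma\times\sqrt\sigma$
in $(t,z_1,z_2,z_3)$. Testing \eqref{eqv} against $\chi^4$ and using $v\ge0$,
\[
\int v^5\chi^4\lesssim\sigma^{-1}\int v\chi^2\lesssim\sigma^{\frac35}\Bigl(\int v^5\chi^4\Bigr)^{\frac15},
\quad\text{so that}\quad\int v^5\chi^4\lesssim\sigma^{\frac34}.
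\]
Tile $\Pi$ by unit cubes $D'$. By Jensen's inequality, $\|\bar v(t)\|_{L^5(D')}\lesssim\sigma^{-1/20}$.
By the Sobolev inequality on $D'$ and \eqref{tr},
\[
\int_\Pi\bar v^5(t)\lesssim\sigma^{-\frac1{20}}\sum_{D'}\bigl(\|\nabla\bar v(t)\|_{L^2(D')}+\|\bar v(t)\|_{L^4(D')}\bigr)^4
\lesssim\sigma^{-\frac1{20}} .
\]
Thus $\int_{I\times\Pi}v^5\lesssim\sigma^{1/2}\tau^{3/4}+\sigma^{-1/20}\tau$, and we choose $\sigma=\tau^{1/4}$.
\end{proof}

\subsection{Passing to the limit}
\begin{proposition}\label{pr:cp}
Let $u_n\in\cN_M$ be bounded in $S(K)$ for every $K$. After extraction, there exists $u\in\cN_M$ such that
$\vec u_n(t)\rightharpoonup\vec u(t)$ in $\cE$ for all $t$, and $u_n\to u$ in $S(K)$ for every $K$.
\end{proposition}
\begin{proof}
\emph{Weak convergence.}
By the theorems of Ascoli and Rellich, we may assume that $\vec u_n(t)\rightharpoonup\vec u(t)$ for all $t$, and that
$u_n\to u$ in $L^\infty_tL^5_x$ on compact sets. The limit solves \eqref{wave} in the sense of distributions and belongs to
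every $S(K)$. By uniqueness in cones, it coincides with a small solution on $\{r>|t|+R\}$ for large $R$. Hence it is a global solution.
By \eqref{G1} and Lemma \ref{le:cone},
\[
\int_{|t|>T}u_n^5\,\cG_\pm\one_K\lesssim_KT^{-\frac1{160}}
\]
uniformly in $n$. Therefore \eqref{IE} passes to the limit, and $u\in\cN_M$.

\emph{Strong convergence.}
Let $\chi\in C_c^\infty(\R^4)$ and $f_n=\chi(u_n-u)$. Since $\Box f_n$ is bounded in $L^1L^2$, the sequence $f_n$ is bounded
in the Strichartz space $L^{5/2}L^{30}$. By interpolation, it suffices to show that $f_n\to0$ in $L^\infty L^6$.
Otherwise, $\|f_n(t_n)\|_{L^6}\ge c>0$ along a subsequence. By \cite{Ge}, there exist $x_n,\mu_n$ such that, after extraction,
$\mu_n^{1/2}f_n(t_n,x_n+\mu_n\cdot)$ has a nonzero weak limit. As $f_n(t_n)\to0$ in $L^2$ with bounded supports, $\mu_n\to0$ and
$(t_n,x_n)$ is bounded. The function $u\in C(\R,L^6)$ does not contribute to this limit.
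The first step, applied to $\mu_n^{1/2}u_n(t_n+\mu_n\cdot,x_n+\mu_n\cdot)$, then yields a nonzero element of $\cN_M$ with finite
$S(\R^4)$ norm. This contradicts \eqref{zero}.
\end{proof}

To measure concentration, we set
\[
\rho_u(X)=\sup\bigl\{\rho>0:\|u\|_{S(B(X,\rho))}\le1\bigr\}.
\]
If $u\in\cN_M\setminus\{0\}$, this function is finite by \eqref{zero}, and it is $1$-Lipschitz. We call $u$ \emph{regular} if
$\inf_{\R^4}\rho_u>0$. Proposition \ref{pr:cp} applies whenever $\rho_{u_n}\ge\rho_0>0$ on balls $B(0,L_n)$ with $L_n\to\infty$,
and the limit then satisfies $\rho_u\ge\rho_0$ on $\R^4$.

\section{A Liouville theorem for the linearized equation}\label{S:4}
\begin{proposition}\label{pr:lin}
Let $h\in C^\infty(\R^4)$ satisfy $\Box h=Vh$ and the following conditions.
\begin{enumerate}[label=\emph{(\roman*)}]
\item $h\ge-C\Theta$, and $h\ge\cG_\pm(Vh)$ for both signs.
\item $\partial_th(\cdot,0)$ is bounded on $\R$, and $\partial_t^2h$, $\nabla\partial_t^2h$ are bounded on $\{r\le1\}$.
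\end{enumerate}
Then $h\in\cZ$. Conversely, any $h\in\cZ$ satisfies $|h|\lesssim\Theta$ and $h=\cG_\pm(Vh)$.
\end{proposition}
\begin{proof}
By (i) and \eqref{Th}, $\cG_\pm(V|h|)$ is finite everywhere.

\emph{Step 1. Equality holds in $h\ge\cG_\pm(Vh)$.}
Let $\bar h$ be the spherical mean of $h$, $H=r\bar h$ and $b=h(\cdot,0)$. Then
\[
\partial_r^2H-\partial_t^2H=-VH,\qquad H(\cdot,0)=0,\qquad\partial_rH(\cdot,0)=b .
\]
We regard $r$ as the evolution variable. By d'Alembert's formula, $H(\cdot,r)=k_r*b$, where
\[
k_r=\frac12\one_{[-r,r]}-\frac12\int_0^rV(\varrho)\,\one_{[\varrho-r,r-\varrho]}*k_\varrho\,d\varrho .
\]
The kernel $k_r$ is even and supported in $[-r,r]$. It is bounded uniformly in $r$ by Gronwall's lemma, since
$\int_0^\infty\varrho V\,d\varrho<\infty$. Taking $b$ constant shows that $\int k_r=2r\Lambda W(r)$.
As $b'$ is bounded, $|\bar h|\lesssim1+|t|+r\lesssim\Theta$.

Let $\mu(s)=\int_0^\infty V(r)k_r(s-r)\,dr$. This function vanishes for $s<0$, $|\mu(s)|\lesssim\langle s\rangle^{-3}$, and
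since $\Lambda W=(-\Delta)^{-1}(V\Lambda W)$,
\[
\int\mu=2\int_0^\infty rV\Lambda W\,dr=1,\qquad\int s\mu(s)\,ds=2\int_0^\infty r^2V\Lambda W\,dr=-\sqrt3 .
\]
Set $\nu(s)=\one_{s>0}\int_s^\infty\mu$ and $\check\nu(s)=\nu(-s)$. Then $|\nu(s)|\lesssim\langle s\rangle^{-2}$ and $\int\nu=-\sqrt3$.
The nonnegative functions $\phi_\pm(t)=(h-\cG_\pm(Vh))(t,0)$ satisfy
\[
\phi_\pm(t)=b(t)-\int_0^\infty V(r)H(t\pm r,r)\,dr=\int\mu(s)\bigl(b(t)-b(t\pm s)\bigr)ds .
\]
That is, $\phi_-=\nu*b'$ and $\phi_+=-\check\nu*b'$. In particular they are bounded, and
\begin{equation}\label{key}
\check\nu*\phi_-+\nu*\phi_+=0 .
\end{equation}
Let $g_T(t)=(1+|t|/T)^{-3/2}$. We have $|g_T(t-s)-g_T(t)|\lesssim|s|T^{-1}g_T(t)$ for $|s|\le T$, and
$\int_{|s|>T}s^{-2}g_T(t-s)\,ds\lesssim T^{-1}g_T(t)$. Hence
\[
|\nu*g_T+\sqrt3g_T|+|\check\nu*g_T+\sqrt3g_T|\lesssim\frac{\log T}T\,g_T .
\]
Integrating \eqref{key} against $g_T$ for large $T$, we find $\int(\phi_-+\phi_+)g_T\le0$. Thus $\phi_\pm=0$.

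The spherical mean of $h-\cG_\pm(Vh)$ is a continuous radial free wave which vanishes at $r=0$. It is therefore zero.
Since $h-\cG_\pm(Vh)\ge0$, we conclude that
\begin{equation}\label{hG}
h=\cG_+(Vh)=\cG_-(Vh)\quad\text{a.e.}
\end{equation}

\emph{Step 2. The function $h$ is a polynomial in $t$.}
This is a variant of Rellich's uniqueness argument. Let $Y$ be a spherical harmonic of degree $l$, and let
$h_Y=r^{-1}H_Y(t,r)Y$ be the corresponding component of $h$. From $|h|\le h+2C\Theta$ and $|\bar h|\lesssim\Theta$, we get
$|h_Y|\lesssim\Theta$. By rotation invariance, $h_Y$ satisfies \eqref{hG}.

Let $\beta$ be a function of $t$ with $\hat\beta\in C_c^\infty(\R\setminus\{0\})$, and let $z=\beta*h_Y=r^{-1}Z(t,r)Y$. Then
$z=\cG_\pm(Vz)$ and
\begin{equation}\label{side}
\partial_r^2Z-\partial_t^2Z=\bigl(l(l+1)r^{-2}-V\bigr)Z .
\end{equation}
Let $e(r)=\sum_\pm\|(\partial_r\pm\partial_t)Z(\cdot,r)\|_{L^\infty}$. Since $\beta$ is the second derivative of a Schwartz function, (ii)
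shows that $z$ and $\nabla_{t,x}z$ are bounded for $r\le1$. By \eqref{side}, $e$ is locally bounded on $[1,\infty)$.
The frequency localization gives $\|Z(\cdot,r)\|_{L^\infty}\lesssim e(r)$, and the potential in \eqref{side} is integrable on $[1,\infty)$.
Integrating along the characteristics and using Gronwall's lemma in both directions, we obtain
$e(1)\lesssim e(r)\lesssim e(1)$ for $r\ge1$.

In particular, $F=Vz$ satisfies $|F|+|\partial_tF|\lesssim\langle x\rangle^{-5}$. With $d=|x-y|$,
\[
(\partial_r\mp\partial_t)(rz)=\frac1{4\pi}\int\Bigl[\pm\frac rd(\partial_rd-1)\,\partial_tF+\partial_r\Bigl(\frac rd\Bigr)F\Bigr](t\pm d,y)\,dy .
\]
For $r\ge1$, the two coefficients are $O(|y|/r)$ if $|y|\le r/2$, and $O(rd^{-1}+rd^{-2})$ otherwise. Hence $e(r)\lesssim1/r$, so $e(1)=0$.
As $\beta$ is arbitrary, the Cauchy data of $H_Y$ on $r=1$ are polynomials in $t$, of degree at most $2$ by (ii).
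By uniqueness for \eqref{side}, $\partial_t^3H_Y=0$ for all $r>0$. Thus
\[
h=h_0(x)+th_1(x)+t^2h_2(x).
\]

\emph{Step 3. Conclusion.}
Since $\cG_\pm(V|h|)(t,0)<\infty$ for all $t$, the functions
\[
r^{-1}V(h_1\pm2rh_2)\quad\text{and}\quad r^{-1}V(h_0\pm rh_1+r^2h_2)
\]
are integrable. Hence so are $Vh_1$ and $Vh_2$. Identifying the powers of $t$ in \eqref{hG}, we find
\begin{gather*}
h_2=(-\Delta)^{-1}(Vh_2),\qquad h_1=(-\Delta)^{-1}(Vh_1)\pm\frac1{2\pi}\int Vh_2,\\
h_0(x)=\frac1{4\pi}\int V\Bigl(\frac{h_0}d+d\,h_2\Bigr)dy\pm\frac1{4\pi}\int Vh_1 .
\end{gather*}
Thus $\int Vh_1=\int Vh_2=0$. By \eqref{nd} and $\int V\Lambda W\ne0$, both $h_1$ and $h_2$ belong to $\operatorname{span}\{\partial_jW\}$.
In particular, $r^{-1}Vh_0$ is integrable. We multiply the last equation by $Vh_2=-\Delta h_2$ and integrate.
The terms containing $h_0$ cancel, and
\[
0=\iint|x-y|\,\Delta h_2(x)\Delta h_2(y)\,dx\,dy=-8\pi\|h_2\|_{L^2}^2 .
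\]
So $h_2=0$, and $h_0\in\cZ_0$ by \eqref{nd}. The converse follows from the same formulas.
\end{proof}

\section{Local decomposition around a soliton}\label{S:5}
We fix a compact set $\cK\subset(0,\infty)\times\{|\ell|<1\}$ of scales and velocities. Constants may depend on $\cK$.

\subsection{Chains of solitons}
Let $P\in\cW$ have parameters $(\lambda,\ell)\in\cK$, and let $|c_P(t)-z|\le1$. For any $P'\in\cW$,
\begin{equation}\label{par}
\min\bigl(1,|\lambda-\lambda'|+|\ell-\ell'|+|c_P(t)-c_{P'}(t)|\bigr)\lesssim\|P-P'\|_{L^1(B((t,z),1))} .
\end{equation}
Indeed, take $(t,z)=0$. The function $P^{-2}$ is a quadratic polynomial whose minimum at time $s$ equals $\lambda$ and is attained
at $c_P(s)$. So the parameters are smooth functions of its coefficients. Moreover, if the polynomial $P^{-2}-(P')^{-2}$ has norm $\delta$,
then $|P-P'|\gtrsim\min(1,\delta)$ on a subset of the unit ball of measure $\gtrsim1$.

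For $(\lambda,\ell)\in\cK$, let $g_{\lambda,\ell}$ be $\lambda$ times the Lorentz boost which maps the time axis to the line $x=\ell t$.
We fix $R_1>5$ such that $g_{\lambda,\ell}(C_0)\subset B(0,R_1-5)$ for all $(\lambda,\ell)\in\cK$.

\begin{definition}
Let $I$ be an interval of $\Z$. An \emph{$\eta$-chain} of $u$ on $I$ is a sequence $(z_j,P_j)_{j\in I}$ in $\R^3\times\cW$ with the
following properties, where $c_j=c_{P_j}(j)$ and $B_j=B((j,z_j),R_1)$.
\begin{enumerate}[label=\emph{(\roman*)}]
\item The parameters $(\lambda_j,\ell_j)$ of $P_j$ belong to $\cK$, $|c_j-z_j|\le1$ and $|z_{j+1}-z_j|\le3$.
\item $\ve_j:=\|u-P_j\|_{L^1(B_j)}=\inf_{P\in\cW}\|u-P\|_{L^1(B_j)}\le\eta$.
\end{enumerate}
\end{definition}

Nothing is required of $u$ outside the balls $B_j$. For small $\eta$, \eqref{par} gives
\begin{equation}\label{step}
|\lambda_{j+1}-\lambda_j|+|\ell_{j+1}-\ell_j|+|c_{j+1}-c_j-\ell_j|\lesssim\ve_j+\ve_{j+1}.
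\end{equation}

\subsection{Consequences of convexity}
Let $\cA f(t,x)=\int_{t-1/2}^{t+1/2}f(s,x)\,ds$. This operator commutes with $\cG_\pm$ and with multiplication by $V$.

\begin{lemma}\label{le:cv}
Consider a chain of $u\in\cN_M$, an index $j\in I$ and a small $\ve>0$ such that
\begin{equation}\label{win}
i\in I\ \text{ and }\ \ve_i\le2\ve\quad\text{for every integer $i$ with }|i-j|\le\ve^{-\frac25}.
\end{equation}
Let $g=(j,c_j)+g_{\lambda_j,\ell_j}$ and $w=\lambda_j^{1/2}u\circ g-W$. Then
\begin{equation}\label{w-}
w\ge\cG_\pm(Vw),\qquad\cA w^-\lesssim\ve\,\Theta .
\end{equation}
Moreover, for any $L\ge1$, if $\ve$ is small enough depending on $L$, then
\begin{gather}
\int_{B((j,c_j),L)}\cG_\pm|u^5-P_j^5|\lesssim_L\ve,\label{far}\\
\inf_{\zeta\in\cZ}\|w-\zeta\|_{L^1(C_k)}\lesssim\ve\quad\text{for }|k|\le L,\label{tan}
\end{gather}
where the constant in \eqref{tan} does not depend on $L$.
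\end{lemma}
\begin{proof}
\emph{Freezing the parameters.}
By \eqref{step}, for $i$ as in \eqref{win},
\[
|\lambda_i-\lambda_j|+|\ell_i-\ell_j|+|c_i-c_{P_j}(i)|\lesssim\ve|i-j|^2\le\ve^{\frac15}.
\]
Let $|k|\le c\,\ve^{-2/5}$ with $c$ small, and let $i$ be an integer nearest to the time coordinate of $g(k,0)$. Then $|i-j|\lesssim|k|$, and
$g(C_k)\subset B_i$ by the choice of $R_1$. Since $\lambda_j^{1/2}P_j\circ g=W$, we obtain
\begin{equation}\label{wk}
\|w\|_{L^1(C_k)}\lesssim\ve_i+\|P_i-P_j\|_{L^1(B_i)}\lesssim\ve\langle k\rangle^2 .
\end{equation}
For $|k|\le L$, the parameters of the soliton $\lambda_j^{1/2}P_i\circ g$ differ from those of $W$ by $O_L(\ve)$.
On $C_k$, it thus equals $W+\zeta+O_L(\ve^2)$ with $\zeta\in\cZ$. This proves \eqref{tan}.

\emph{The negative part.}
Since $u\ge0$, we have $w^-\le W\le1$. Together with \eqref{wk}, this gives
\begin{equation}\label{wk2}
\|w^-\|_{L^1(C_k)}\lesssim\ve\langle k\rangle^{\frac52}\quad\text{for all }k\in\Z .
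\end{equation}
Let $F=(W+w)^5-W^5$. By the invariance of \eqref{IE}, $w=\cG_\pm F$, and by convexity $F\ge Vw$. Hence $w\ge\cG_\pm(Vw)$ and
\[
\cA w^-\le\cG_-(V\cA w^-).
\]
Let $m=\|\cA w^-/\Theta\|_{L^\infty}\le1$. We split the integral in $y$ which defines the right-hand side.
The region $|y|>R_0$ contributes at most $m\Theta/4$. So does the region $|x-y|<\delta$, for a small absolute constant $\delta$.
In the remaining region $|x-y|\gtrsim\langle x\rangle$, and by \eqref{wk2} the contribution is at most
\[
\frac C{\langle x\rangle}\int_{|s-t+r|\le R_0+1}\int_{|y|\le R_0}w^-(s,y)\,dy\,ds\lesssim\ve\,\Theta(t,x).
\]
Thus $m\le m/2+C\ve$, which proves \eqref{w-}.

\emph{The source term.}
We have $\cG_\pm|F|=w+2\cG_\pm F^-\le w+2\cG_\pm(Vw^-)$. By \eqref{Th}, \eqref{w-} and \eqref{wk},
\[
\int|F|\,\cG_\mp\one_{C_k}=\int_{C_k}\cG_\pm|F|\lesssim\ve\langle k\rangle^{\frac52}\quad\text{for }|k|\le c\,\ve^{-\frac25}.
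\]
By \eqref{G1}, $\int_K\cG_\pm|F|\lesssim_K\ve$ for any $K$ and small $\ve$. In the original variables, this is \eqref{far}.
\end{proof}

\subsection{Decay along a chain}
\begin{proposition}\label{pr:dec}
For any $\rho_0>0$, there exists $\eta_0=\eta_0(M,\cK,\rho_0)>0$ with the following property. Assume that $u\in\cN_M$ has an
$\eta_0$-chain on $I$, and that $\rho_u(t,x)\ge\rho_0$ for $\inf I\le t\le\sup I$. Then, for all $j\in I$,
\[
\ve_j\le\Bigl(\frac5{\operatorname{dist}(j,\Z\setminus I)}\Bigr)^{\frac52}.
\]
\end{proposition}
\begin{proof}
We claim that, for small $\eta_0$, no index $j$ satisfies \eqref{win} with $\ve=\ve_j>0$.
The result then follows by a doubling argument, as in \cite{PQS}. Indeed, if $\ve_j>0$, then within a distance $\ve_j^{-2/5}$ of $j$
there is either an integer outside $I$, or an index $i$ with $\ve_i>2\ve_j$. Since the $\ve_i$ are bounded, by iterating we leave $I$ after
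a total distance at most $\ve_j^{-2/5}\sum_{p\ge0}2^{-2p/5}\le5\ve_j^{-2/5}$.

Assume that the claim is false. After translations, we obtain $u_n\in\cN_M$ with chains satisfying \eqref{win} for $j=0$, $z_0=0$ and
$\ve=\delta_n\to0$, where
\begin{equation}\label{min}
0<\delta_n=\|u_n-P^n\|_{L^1(B(0,R_1))}=\inf_{P\in\cW}\|u_n-P\|_{L^1(B(0,R_1))}
\end{equation}
and $P^n$ is the soliton of index $0$. Let $g_n$ and $w_n$ be given by Lemma \ref{le:cv}, and let $h_n=w_n/\delta_n$.
We may assume that $P^n$ and $g_n$ converge.

\emph{Step 1. The nonlinear terms are negligible.}
Let $\omega_n=u_n-P^n$. By \eqref{IE},
\begin{equation}\label{om}
|\omega_n|\le\cG_-|u_n^5-(P^n)^5| .
\end{equation}
So $\|\omega_n\|_{L^1(K)}\lesssim_K\delta_n$ by \eqref{far}. By Proposition \ref{pr:cp}, $\omega_n\to0$ in every $S(K)$. We prove that
\begin{equation}\label{quad}
\int_K\omega_n^2+|\omega_n|^5=o(\delta_n).
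\end{equation}
Let $f=\chi\omega_n$, where $\chi\in C^\infty_c(\R^4)$ equals $1$ on $K$. Then $f\to0$ in $L^5L^{10}$, while $f$ is bounded in $L^{5/2}L^{30}$ and
$\partial_tf$ is bounded in $L^\infty L^2$. Integrating in time,
\[
\cG_+(f^4)(s,y)\lesssim\iint\frac{|f|^3|\partial_tf|}{|x-y|}\,dx\,dt\lesssim\int\Bigl\|\frac{f^3(t)}{|\cdot-y|}\Bigr\|_{L^2}dt .
\]
Splitting at $|x-y|=a$ and optimizing in $a$, we have
\[
\Bigl\|\frac{f^3}{|\cdot-y|}\Bigr\|_{L^2}\lesssim\inf_{a>0}\bigl(a^{\frac15}\|f\|_{L^{30}}^3+a^{-\frac25}\|f\|_{L^{10}}^3\bigr)
\lesssim\|f\|_{L^{30}}^2\|f\|_{L^{10}} .
\]
For large $|y|$, this norm is also $O(|y|^{-1}\|f\|_{L^{10}}^3)$. Hence $\cG_+(f^4)\le o(1)\langle y\rangle^{-1}$ uniformly, and this function
vanishes unless $|s+|y||\le C$. By \eqref{G1} and the inequality $|\omega_n|\le a+a^{-3}\omega_n^4$, valid for all $a>0$, there is a compact set $K'$ such that
\[
\cG_+\bigl(\one_K(|\omega_n|+\omega_n^4)\bigr)\le o(1)\,\cG_+\one_{K'} .
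\]
By \eqref{om} and duality, the left-hand side of \eqref{quad} is at most $o(1)\int_{K'}\cG_-|u_n^5-(P^n)^5|$. Now \eqref{far} gives \eqref{quad}.

\emph{Step 2. The weak limit.}
The sequence $h_n$ is bounded in $L^1_{\rm loc}$. After extraction, it converges weakly to a Radon measure $h$, and $\Box h=Vh$ by \eqref{quad}.
Let $\chi_R(x)$ be a smooth cut-off function, $\one_{r\le R}\le\chi_R\le\one_{r\le2R}$, and let $T_\pm f=\cG_\pm(\chi_RVf)$.
The adjoint of $T_\pm$ maps $C_c^\infty$ to itself, so $T_\pm$ is continuous on distributions. By \eqref{Th} and \eqref{w-},
\begin{equation}\label{T}
h_n\ge T_\pm h_n-e_n,\quad\text{where }e_n\ge0\text{ and }\cA e_n\lesssim R^{-\frac12}\Theta .
\end{equation}

Let $0\le\theta\in C_c^\infty(-\frac12,\frac12)$, and let $h^\theta=\theta*h$ be the convolution in time. It is smooth, by elliptic regularity
applied to $-\Delta h^\theta=Vh^\theta-\partial_t^2h^\theta$ and to the time derivatives of this equation.
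By \eqref{w-} and \eqref{T},
\[
h^\theta\ge-C_\theta\Theta,\qquad h^\theta\ge T_\pm h^\theta-C_\theta R^{-\frac12}\Theta .
\]
Letting $R\to\infty$ and using Fatou's lemma, we see that $h^\theta$ satisfies (i) of Proposition \ref{pr:lin}.

By \eqref{tan}, for each $k\in\Z$ there is $\zeta_k\in\cZ$ such that the mass of $|h-\zeta_k|$ in the interior of $C_k$ is bounded
independently of $k$. By the same elliptic estimates, each derivative of $h^\theta-\theta*\zeta_k$ is bounded on $\{|t-k|\le1,\ r\le1\}$,
uniformly in $k$. Since $\partial_t^2\zeta=0$ and $\partial_t\zeta(t,0)=0$ for $\zeta\in\cZ$, condition (ii) holds as well.
Thus $h^\theta\in\cZ$ for all $\theta$, and so $h\in\cZ$.

\emph{Step 3. Strong convergence.}
Let $\tilde h_n=h_n-h$. Since $h=\cG_-(Vh)$ and $|h|\lesssim\Theta$, \eqref{T} also holds for $\tilde h_n$. The operator $T_-$ preserves
positivity, and $T_-\Theta\lesssim\Theta$ uniformly in $R$. Iterating, we get
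\[
\tilde h_n\ge T_-^3\tilde h_n-e_n',\quad\text{where }e'_n\ge0\text{ and }\cA e'_n\lesssim R^{-\frac12}\Theta .
\]
The kernel of $\cG_-^2$ is the bounded function $(8\pi)^{-1}\one_{t>r}$. So, for fixed $R$, $T_-^2\tilde h_n$ is bounded in $L^\infty_{\rm loc}$,
and $T_-^3\tilde h_n$ is bounded in $H^1_{\rm loc}$ by the energy estimate. As the latter tends to $0$ in the sense of distributions,
it tends to $0$ in $L^1_{\rm loc}$. Letting $n\to\infty$ and then $R\to\infty$, we find that $\tilde h_n^-\to0$ in $L^1_{\rm loc}$.
Since $|\tilde h_n|=\tilde h_n+2\tilde h_n^-$ and $\tilde h_n\rightharpoonup0$, it follows that $h_n\to h$ in $L^1_{\rm loc}$.

Finally, as $h\in\cZ$, there exist solitons equal to $W+\delta_nh+O(\delta_n^2)$ on compact sets. In the original variables,
they are at a distance $o(\delta_n)$ from $u_n$ in $L^1(B(0,R_1))$. This contradicts \eqref{min}.
\end{proof}

Decreasing $\eta_0$, we may assume that any $\eta_0$-chain satisfies \eqref{step} and
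\begin{equation}\label{low}
\|u\|_{L^1(B_j)}\ge\eta_0\quad\text{for all }j\in I .
\end{equation}

\section{Classification of non-radiative solutions}\label{S:6}
\subsection{Solutions with an infinite chain}
\begin{lemma}\label{le:dec}
Let $u\in\cN_M$ be regular and nonzero. There exist $t_n\to+\infty$, $J\ge1$, solitons $P^1,\dots,P^J$ and points $x^k_n$, with
$|x_n^k|\le t_n$ and $|x^k_n-x^m_n|\to\infty$ for $k\ne m$, such that
\[
\Bigl\|\vec u(t_n)-\sum_k\vec P^k(0,\cdot-x^k_n)\Bigr\|_\cE\to0,\qquad u(t_n+\cdot,x^k_n+\cdot)\to P^k\ \text{ in every }S(K).
\]
\end{lemma}
\begin{proof}
We apply Theorem \ref{th:0}. Since $v_+=0$ and $u\neq0$, we have $J\ge1$. Fix $k$, write $\lambda_n=\lambda_n^k$, and let
$u_n=\lambda_n^{1/2}u(t_n+\lambda_n\cdot,x^k_n+\lambda_n\cdot)$. Then $u_n(0)\rightharpoonup Q^k_{\ell^k}$. Hence $Q^k\ge0$, and the traveling waves are solitons.

If $\lambda_n\to0$ along a subsequence, then $\inf\rho_{u_n}\to\infty$, and Proposition \ref{pr:cp} contradicts \eqref{zero}.
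Next, $\partial_tu_n$ is bounded in $L^\infty L^2$ and $u_n(0)$ has a positive weak limit. Therefore,
\[
1\lesssim\int_{r>|t|}\frac{u_n^5}r=\lambda_n^{-\frac12}\int_{|x-x^k_n|>|t-t_n|}\frac{u^5}{|x-x_n^k|},
\]
and $\lambda_n$ is bounded by Lemma \ref{le:ch}. After extraction, all the scales have positive limits, which gives the first
convergence and the separation of the centers. The second convergence follows from Proposition \ref{pr:cp} and uniqueness for the Cauchy problem.
\end{proof}

We use the following consequence of \cite[Corollary 2]{DKM20}.

\begin{proposition}[\cite{DKM20}]\label{pr:dkm}
For any $P\in\cW$, there exists $\delta>0$ such that any global solution of \eqref{wave} satisfying \eqref{NR} and
$\|\vec u(0)-\vec P(0)\|_\cE\le\delta$ is a soliton.
\end{proposition}

\begin{lemma}\label{le:half}
Let $u\in\cN_M$ satisfy $\rho_u\ge\rho_0$ on $\R^4$. If $u$ has an $\eta_0(M,\cK,\rho_0)$-chain on a half-line, then $u\in\cW$.
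\end{lemma}
\begin{proof}
By translation and time reversal, we assume that $I=\N$. By Proposition \ref{pr:dec}, $\ve_j\le(5/j)^{5/2}$.
By \eqref{step}, there exists $\ell_*$, $|\ell_*|<1$, such that
\begin{equation}\label{line}
\ell_j=\ell_*+O(j^{-\frac32}),\qquad c_j=j\ell_*+O(1).
\end{equation}
Moreover, \eqref{win} holds with $\ve=(10/j)^{5/2}$. Hence, by \eqref{far}, for any $L$ and large $j$,
\begin{equation}\label{up}
\int|u^5-P_j^5|\,\cG_+\one_{B((j,c_j),L)}\lesssim_Lj^{-\frac52}.
\end{equation}

By \eqref{low}, $u\ne0$, so Lemma \ref{le:dec} applies. Assume that $J\ge2$. After extraction, one of the sequences $x_n=x^k_n$ satisfies
$|x_n-t_n\ell_*|\to\infty$. Let $D_n=B((t_n,x_n),1)$. The future light cone of $(t_n,x_n)$ meets the line $x=t\ell_*$ at a time
$s_n\in[t_n,Ct_n]$. Let $j_n=\lfloor s_n\rfloor$. By \eqref{line}, for a large fixed $L$,
\[
\cG_+\one_{B((j_n,c_{j_n}),L)}\gtrsim t_n^{-1}\ \text{ on }D_n,\qquad\text{and}\qquad\sup_{D_n}P_{j_n}\to0 .
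\]
Since $\int_{D_n}u^5\gtrsim1$, \eqref{up} gives $t_n^{-1}\lesssim t_n^{-5/2}$, which is absurd. Thus $J=1$, and Proposition~\ref{pr:dkm}
applies to $u(t_n+\cdot,x_n^1+\cdot)$ for large $n$.
\end{proof}

\subsection{Persistence of a soliton}
\begin{lemma}\label{le:per}
Let $u_n\in\cN_M$, $a_n\to\infty$ and $b_n\in\N\cup\{\infty\}$ be such that $\rho_{u_n}(t,x)\ge\rho_0$ for $-a_n<t<b_n+a_n$.
Assume that $u_n\to P\in\cW$ in $L^1_{\rm loc}$, and let $\cK$ be a compact neighborhood of the scale and velocity of $P$.
Then, for large $n$, $u_n$ has an $\eta_0(M,\cK,\rho_0)$-chain on $\Z\cap[0,b_n]$.
\end{lemma}
\begin{proof}
We start with a consequence of \eqref{par}. Let $P'\in\cW$ have parameters in the interior of $\cK$, let $B=B((j,c_{P'}(j)),R_1)$,
and let $v_n\to P'$ in $L^1(B)$. Then, for large $n$, the distance from $v_n$ to $\cW$ in $L^1(B)$ is attained. It tends to $0$, and
the parameters of the minimizers tend to those of $P'$.

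Fix a small $\eta\le\eta_0$. For large $n$, this observation gives an $\eta$-chain of $u_n$ on $\{0\}$, whose soliton tends to $P$.
We extend it to the right, one index at a time, for as long as possible. Assume that along a subsequence the process stops at some $j_n<b_n$.
By Proposition~\ref{pr:dec},
\[
\sum_{j=0}^{j_n}\ve_j\lesssim\sum_{d\ge1}\min\bigl(\eta,d^{-\frac52}\bigr)\lesssim\eta^{\frac35}.
\]
By \eqref{step}, if $\eta$ is small enough, all the $(\lambda_j,\ell_j)$ lie in a fixed compact subset of the interior of $\cK$.

By Proposition \ref{pr:cp}, we may assume that $v_n=u_n(j_n+\cdot,z_{j_n}+\cdot)$ converges to some $v\in\cN_M$ with $\rho_v\ge\rho_0$.
If $j_n$ is bounded, $v$ is a translate of $P$. If $j_n\to\infty$, then after a diagonal extraction the translated chains converge to an
$\eta$-chain of $v$ on $-\N$, and $v\in\cW$ by Lemma \ref{le:half}.

In both cases $v\in\cW$, so by minimality the last soliton of the translated chain converges to $v$. Hence the parameters of $v$ are in
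the interior of $\cK$, $|c_v(0)|\le1$ and $|c_v(1)|\le2$. The initial observation, with $P'=v$ and $j=1$, extends the chain to $j_n+1$ for
large $n$. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{th:1}}
Let $u\in\cN_M\setminus\{0\}$.

\emph{A regular solution is a soliton.}
If $u$ is regular, Lemma \ref{le:dec} provides translates of $u$ which converge to a soliton. By Lemma \ref{le:per} with $b_n=\infty$,
one of them has an $\eta_0$-chain on $\N$. By Lemma \ref{le:half}, $u\in\cW$.

\emph{Every solution is regular.}
The function $m(t)=\inf_x\rho_u(t,x)$ is Lipschitz, and it is positive since $u\in L^5_{\rm loc}L^{10}$. Assume that $\inf m=0$.
For each $n\ge1$, there exists $t_n$ such that
\[
\mu_n:=m(t_n)\le\frac1n,\qquad m(t)\ge\frac{\mu_n}2\quad\text{for }|t|\le|t_n|+n\mu_n .
\]
Indeed, start from any time where $m\le1/n$ and, as long as the second condition fails, move to a time which violates it.
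An infinite sequence of such moves would remain bounded while $m$ tends to $0$, which is impossible.

After extraction and time reversal, we may assume that $t_n\le0$. Choose $x_n$ such that $\rho_u(t_n,x_n)<2\mu_n$, and set
\[
u_n=\mu_n^{\frac12}u(t_n+\mu_n\cdot,x_n+\mu_n\cdot),\qquad b_n=\lfloor|t_n|/\mu_n\rfloor .
\]
Then $\rho_{u_n}\ge\frac12$ for $-n<t<b_n+n$, and $\|u_n\|_{S(B(0,2))}\ge1$. By Proposition \ref{pr:cp}, a subsequence converges to a nonzero
regular element of $\cN_M$, which is a soliton by the first part. By Lemma~\ref{le:per}, $u_n$ has an $\eta_0$-chain on $\{0,\dots,b_n\}$
for large $n$. By \eqref{low},
\[
\|u_n\|_{L^1(B_{b_n})}\ge\eta_0 .
\]
In the original variables, $B_{b_n}$ is a ball of radius $R_1\mu_n$ contained in $\{|t|\le(R_1+1)\mu_n\}$. By H\"older's inequality and
$u\in C(\R,L^6)$,
\[
\|u_n\|_{L^1(B_{b_n})}\lesssim\sup_{|t|\le1,\ y\in\R^3}\|u(t)\|_{L^6(|x-y|\le R_1\mu_n)}\to0 .
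\]
This contradiction shows that $u$ is regular, and completes the proof.\qed

\end{document}
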